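\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\m}{\mathbf{m}}

\begin{document}

\title[Rare resonances and dyadic approximation]{Rare resonances of self-similar measures and dyadic approximation in the Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove Velani's conjecture on dyadic approximation in the middle-third Cantor set, together with an asymptotic formula for the number of solutions. The result holds for moving targets, for every non-atomic homogeneous self-similar measure with algebraic contraction ratio, and in every integer base multiplicatively independent of that ratio. In such a base, typical points are also Poisson generic and have discrepancy $O(N^{-1/2+\epsilon})$.
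\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $K$ be the middle-third Cantor set, let $\nu$ be the Cantor--Lebesgue measure on $K$, and write $\|y\|$ for the distance from $y\in\mathbb{R}$ to $\mathbb{Z}$. Given a non-increasing function $\psi:\mathbb{N}\rightarrow[0,\infty)$, put
\[
D(\psi)=\{x\in\mathbb{R}\::\:\|2^{n}x\|<\psi(n)\mbox{ for infinitely many }n\}.
\]
Cassels \cite{C} and Schmidt \cite{Sc} showed that $\nu$-a.e.\ point is normal in base $2$; see \cite{HS} for extensive generalizations. Velani conjectured that $\nu$ also imitates Lebesgue measure on shrinking targets, that is,
\begin{equation}
\nu(D(\psi))=\begin{cases}
0 & \mbox{if }\sum_{n}\psi(n)<\infty,\\
1 & \mbox{if }\sum_{n}\psi(n)=\infty.
\end{cases}\label{EV}
\end{equation}
The conjecture is recorded by Allen, Chow and Yu in \cite{ACY}. The corresponding problem for triadic rationals was solved by Levesley, Salp and Velani \cite{LSV}, and the one for all rationals by B\'enard, He and Zhang \cite{BHZ}.

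Progress on (\ref{EV}) is usually measured on the functions $\psi(n)=n^{-\tau}$, where the predicted threshold is $\tau=1$. A covering argument gives measure zero for $\tau>\log3/\log2\approx1.585$, and the endpoint was reached in \cite{ACY}. Allen, Baker, Chow and Yu \cite{ABCY} lowered this exponent by about $0.03$. On the divergence side, Baker \cite{B} obtained full measure, with an asymptotic formula, for $\tau=0.01$. We know of no earlier result that approaches $\tau=1$ from either side. For measures whose Fourier transform decays like a large power of the logarithm, a sharp counting theorem was proved by Pollington, Velani, Zafeiropoulos and Zorin \cite{PVZZ}. It does not apply to $\nu$, whose Fourier transform does not tend to zero.

We prove (\ref{EV}) in the following setting, which is fixed throughout. Let $\theta\in\mathbb{C}$ be an algebraic number with $|\theta|>1$. Let $X_{1},X_{2},\ldots$ be i.i.d.\ non-constant random variables with finitely many complex values, which are assumed real when $\theta$ is real. Set
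\[
Z=\sum_{j\ge1}X_{j}\theta^{-j},
\]
and let $\mu$ be the distribution of $\re Z$. For real $\theta$ we obtain all the non-atomic homogeneous self-similar measures on $\mathbb{R}$ with ratio $\theta^{-1}$. For non-real $\theta$ we obtain the orthogonal projections of the planar ones. No separation condition is imposed, and the translations need not be algebraic. Finally, let $a\ge2$ be an integer with
\begin{equation}
a^{i}\ne\theta^{j}\quad\mbox{for all integers }i,j\ge1.\label{EI}
\end{equation}
An arc is an interval in $\mathbb{R}/\mathbb{Z}$, and membership in an arc is understood modulo $1$.

\begin{thm}
\label{T1}Let $I_{1},I_{2},\ldots$ be arcs whose lengths $\psi(n)=|I_{n}|$ are non-increasing, and write $\Psi(N)=\sum_{n\le N}\psi(n)$. If $\Psi$ is bounded, then $\mu$-a.e.\ $x$ satisfies $a^{n}x\in I_{n}$ for only finitely many $n$. If $\Psi$ is unbounded, then for $\mu$-a.e.\ $x$ and every $\epsilon>0$,
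\[
\#\{1\le n\le N\::\:a^{n}x\in I_{n}\}=\Psi(N)+O_{x,\epsilon}\bigl(\Psi(N)^{1/2+\epsilon}\bigr).
\]
\end{thm}

Taking $\theta=3$, $a=2$, $X_{j}$ uniform on $\{0,2\}$, and arcs centred at $0$, gives the following.

\begin{cor}
Velani's conjecture (\ref{EV}) is true.
\end{cor}

The method also determines finer statistics of the digits. For $x\in\mathbb{R}$ and $k\ge1$, choose a word uniformly from $\{0,\ldots,a-1\}^{k}$, and mark the points $n/a^{k}$ for which this word occurs at position $n$ in the base $a$ expansion of $x$. The number $x$ is called Poisson generic in base $a$ if, as $k\rightarrow\infty$, these point processes converge in distribution to the Poisson process of intensity $1$ on $[0,\infty)$. This property is strictly stronger than normality, and Peres and Weiss proved that it holds Lebesgue almost everywhere (see \cite{ABM}).

\begin{thm}
\label{T2}For $\mu$-a.e.\ $x$, the number $x$ is Poisson generic in base $a$, and for every $\epsilon>0$,
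\begin{equation}
\sup_{I\;\mathrm{arc}}\Bigl|\#\{1\le n\le N\::\:a^{n}x\in I\}-N|I|\Bigr|=O_{x,\epsilon}(N^{1/2+\epsilon}).\label{ED}
\end{equation}
\end{thm}

A related phenomenon appears in Rapaport's construction \cite{R} of a planar self-similar measure with dense rotations and singular projections, which builds on work of Erd\H{o}s \cite{Er} and of Nazarov, Peres and Shmerkin \cite{NPS}. There the Fourier transform is an infinite product. It stays away from zero at certain resonant frequencies, because the powers of a complex Pisot number put almost all of the phases close to integers. An irrational rotation spreads these frequencies over all directions, and Baire's theorem produces rays that pass close to infinitely many of them.

There is a similar picture with the sequence $(a^{n})$ in place of a ray, the rotation being by $\log a$ modulo $\log|\theta|$. The argument of \cite{R} carries over, and shows that resonances really can recur along this sequence.

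\begin{prop}
\label{PB}For all $t$ in a dense $G_{\delta}$ subset of $[1,2]$, there are infinitely many $n$ such that $2^{n}tK$ misses the arc $[\frac{5}{12},\frac{7}{12}]$.
\end{prop}

Dilates of $\nu$ belong to our class, so monotonicity cannot be removed from Theorem \ref{T1}. We do not know whether it can be removed for $\nu$ itself.

The main point of the paper is that resonances are rare. Reading the product formula backwards, we show that a resonant frequency is, up to a fixed factor, close to a short sum of powers of $\theta$. We then compare two resonant frequencies, and deduce from the subspace theorem that they repel each other. Repulsion at all scales leaves only $N^{o(1)}$ resonant times up to $N$, and away from these times $\mu$ is very close to Lebesgue measure.

This count also says something about integers written in two bases.

\begin{cor}
\label{C2}Let $a,b\ge2$ be multiplicatively independent integers, and let $L,\epsilon>0$. For all but $O(N^{\epsilon})$ of the integers $0\le n\le N$, every integer in $[e^{n},e^{n+1})$ has more than $L\log N$ nonzero digits in the bases $a$ and $b$ combined.
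\end{cor}

Senge and Straus \cite{SS} proved that the combined number of digits tends to infinity, and Stewart \cite{St} gave an effective lower bound of order $\log n/\log\log n$ valid for every $n$. Bounds of Stewart's type were brought to bear on (\ref{EV}) in \cite{ACY}. The subspace theorem has been applied to digit problems before, for instance in \cite{Sl} and \cite{BE}. Because we rely on it, our constants are ineffective.

In Section \ref{S2} we describe the resonances of $\mu$ and state two propositions. The first counts resonances and is proved in Section \ref{S3}. The second compares $\mu$ with Lebesgue measure and is proved in Section \ref{S4}. Theorems \ref{T1} and \ref{T2} are deduced in Section \ref{S5}.

\section{\label{S2}Resonances of $\mu$}

All constants may depend on $\theta$, $a$ and the law of $X_{1}$. We denote Lebesgue measure on $[0,1]$ by $\m$. For $n\ge0$ and an arc $I$ write
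\[
A(n,I)=\{x\in\mathbb{R}\::\:a^{n}x\in I\}.
\]
We begin with the category argument.

\begin{proof}[Proof of Proposition \ref{PB}]
For $M\ge1$ let $U_{M}$ be the set of $t\in[1,2]$ with $|2^{n}t-3^{j}|<\frac{1}{12}$ for some $n\ge M$ and $j\ge0$. This set is open, and it is dense since $\log2/\log3$ is irrational. Thus $\bigcap_{M}U_{M}$ is a dense $G_{\delta}$ set. The set $3^{j}K$ lies in $K+\mathbb{Z}$, so it misses the arc $(\frac{1}{3},\frac{2}{3})$. As $K\subset[0,1]$, the set $2^{n}tK$ misses $[\frac{5}{12},\frac{7}{12}]$ whenever $|2^{n}t-3^{j}|<\frac{1}{12}$.
\end{proof}

At resonant times we shall only need the following crude estimate. It rests on a standard non-concentration argument (compare \cite{FL}), which is given at the end of the section.

\begin{lem}
\label{LF}There exists $\gamma\in(0,1]$ such that $\mu(A(n,I))=O(|I|^{\gamma})$, uniformly in $n\ge0$ and in the arc $I$.
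\end{lem}

Fix a nonzero difference $q$ of two values that $X_{1}$ takes with positive probability. For $\xi\in\mathbb{R}$ set $\widehat{\mu}(\xi)=\int e^{2\pi i\xi x}\,d\mu(x)$ and
\[
W_{\theta}(\xi)=\sum_{j\ge1}\|\xi\,\re(q\theta^{-j})\|^{2},\qquad W_{a}(\xi)=\sum_{j\ge1}\|\xi a^{-j}\|^{2}.
\]
By independence, $\widehat{\mu}(\xi)$ is the product of the numbers $\mathbb{E}\exp(2\pi i\xi\,\re(X_{j}\theta^{-j}))$. There is $c_{0}>0$ such that the $j$th factor has modulus at most $1-c_{0}\|\xi\,\re(q\theta^{-j})\|^{2}$. Therefore
\begin{equation}
|\widehat{\mu}(\xi)|\le\exp(-c_{0}W_{\theta}(\xi)).\label{EP}
\end{equation}

If $|\xi|\ge1$, we call $\lfloor\log|\xi|\rfloor$ the \emph{level} of $\xi$. The next lemma turns a bound on $W_{\theta}$ or $W_{a}$ into a short expansion. Its proof, which uses Pisot's device of applying the minimal polynomial to a sequence of nearest integers, is also postponed.

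\begin{lem}
\label{LE}Let $\beta\in\{a,\theta\}$. There exist $\kappa_{\beta}\in\mathbb{C}\setminus\{0\}$ and $C>0$ such that, for each real $\xi$ with $|\xi|\ge1$, there are integers $e_{0},e_{1},\ldots$ in $[-C,C]$ with the following properties:
\begin{itemize}
\item $|\kappa_{\beta}\xi-\sum_{j\ge0}e_{j}\beta^{j}|\le C$;
\item $e_{j}=0$ whenever $|\beta|^{j}>C|\xi|$;
\item at most $C(1+W_{\beta}(\xi))$ of the $e_{j}$ are nonzero.
\end{itemize}
\end{lem}

We fix such integers, and call them the digits of the \emph{$\beta$-expansion} of $\xi$. Our first proposition says that both expansions can be short at only a few levels.

\begin{prop}
\label{PC}Let $L,\epsilon>0$. The number of $0\le n\le N$ for which some real $\xi$ of level $n$ satisfies
\[
W_{a}(\xi)+W_{\theta}(\xi)\le L\log N
\]
is $O_{L,\epsilon}(N^{\epsilon})$.
\end{prop}

Corollary \ref{C2} is the case $\theta=b$, $q=1$. Indeed, for a positive integer $\xi$, the quantity $W_{b}(\xi)$ is at most the sum of the fractional parts of $\xi b^{-j}$, $j\ge1$. Each nonzero base $b$ digit contributes at most $1$ to that sum, and the same is true in base $a$.

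The second proposition contains all the information on $\mu$ that we need, apart from Lemma \ref{LF}. For a probability measure $\sigma$ we write $\mathrm{Cov}_{\sigma}(A,A')=\sigma(A\cap A')-\sigma(A)\sigma(A')$.

\begin{prop}
\label{PT}There exists $E\subset\mathbb{N}$, with $\#(E\cap[1,N])=O_{\epsilon}(N^{\epsilon})$ for every $\epsilon>0$, such that the following hold uniformly in the arcs involved.
\begin{enumerate}
\item If $n\notin E$, $0\le n'<n$, $A=A(n,I)$ and $A'=A(n',I')$, then
\[
\mu(A)=|I|+O(n^{-3})\quad\mbox{and}\quad\mathrm{Cov}_{\mu}(A,A')=\mathrm{Cov}_{\m}(A,A')+O(n^{-3}).
\]
\item If $n_{1},\ldots,n_{r}$ are integers in $[\sqrt{N},N]\setminus E$, not necessarily distinct, then
\[
\mu\Bigl(\bigcap_{i=1}^{r}A(n_{i},I_{i})\Bigr)=\m\Bigl(\bigcap_{i=1}^{r}A(n_{i},I_{i})\Bigr)+O_{r}(N^{-r-1}).
\]
\end{enumerate}
\end{prop}

\subsection*{Proofs of Lemmas \ref{LF} and \ref{LE}}

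\begin{proof}[Proof of Lemma \ref{LF}]
Let $U=\{\pm1\}$ if $\theta$ is real, and let $U$ be the unit circle otherwise. Denote the support of $Z$ by $\Lambda$. Both $q\theta^{-1}$ and $q\theta^{-2}$ lie in $\Lambda-\Lambda$, so $\re(u\Lambda)$ is not a singleton for any $u\in U$. By compactness there is $\rho>0$ such that all these sets have diameter greater than $3\rho$. Choose $\ell\ge1$ with $|\theta|^{-\ell}\mathrm{diam}(\Lambda)<\rho$. For every $u\in U$ and every interval $J$ of length at most $\rho$, some value of $(X_{1},\ldots,X_{\ell})$ then forces $\re(uZ)\notin J$.

Let $f(\delta)$ be the supremum of $\mathbb{P}(\re(uZ)\in J)$ over $u\in U$ and intervals $J$ of length $\delta$. Conditioning on $X_{1},\ldots,X_{\ell}$ gives $f(\delta)\le(1-c)f(|\theta|^{\ell}\delta)$ for $\delta\le\rho$, with a constant $c>0$. Hence $f(\delta)=O(\delta^{\gamma})$ for some $\gamma\in(0,1]$.

Now take $j$ with $|\theta|^{j}\le a^{n}<|\theta|^{j+1}$. Given $X_{1},\ldots,X_{j}$, the variable $a^{n}\re Z$ is distributed as a translate of $t\,\re(uZ)$, for some $u\in U$ and $1\le t<|\theta|$. Its range meets $O(1)$ integer translates of $I$, and the lemma follows.
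\end{proof}

\begin{proof}[Proof of Lemma \ref{LE}]
We treat $\beta=\theta$; for $\beta=a$ replace $q$ by $1$. Let $P(X)=\sum_{i=0}^{d}p_{i}X^{i}\in\mathbb{Z}[X]$ be the minimal polynomial of $\beta$. For $j\in\mathbb{Z}$ put $y_{j}=\xi\,\re(q\beta^{-j})$, and let $Y_{j}$ be a nearest integer to $y_{j}$. Since $\sum_{i}p_{i}y_{j-i}=0$, the integers
\[
e_{j}:=\sum_{i=0}^{d}p_{i}Y_{j-i}=\sum_{i=0}^{d}p_{i}(Y_{j-i}-y_{j-i})
\]
are bounded and satisfy $\sum_{j\ge0}e_{j}^{2}=O(1+W_{\beta}(\xi))$. They vanish once $|\beta|^{j}/|\xi|$ is large. This gives the last two properties. Using $P(\beta)=0$ we get
\[
\sum_{j\ge0}e_{j}\beta^{j}=\sum_{i=0}^{d}p_{i}\beta^{i}\sum_{l\ge-i}Y_{l}\beta^{l}=\sum_{i=1}^{d}p_{i}\sum_{l=1}^{i}y_{-l}\beta^{i-l}+O(1).
\]
If $\beta$ is real, the last double sum equals $q\beta P'(\beta)\xi$. Otherwise it equals
\[
\frac{\xi}{2}\Bigl(q\beta P'(\beta)+\overline{q\beta}\,\frac{P(\beta)-P(\overline{\beta})}{\beta-\overline{\beta}}\Bigr)=\frac{1}{2}q\beta P'(\beta)\xi.
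\]
As $P'(\beta)\ne0$, the first property holds as well.
\end{proof}

\section{\label{S3}Proof of Proposition \ref{PC}}

Let $F=\mathbb{Q}(\theta)\subset\mathbb{C}$. We use the usual absolute values $|\cdot|_{v}$ on $F$ that satisfy the product formula. In particular, the inclusion in $\mathbb{C}$ gives $|\cdot|$ if $\theta$ is real and $|\cdot|^{2}$ otherwise. Write $h(y)=\sum_{v}\log^{+}|y|_{v}$ for the logarithmic height.

Fix an integer $p\ge1$ such that $p\theta$ is an algebraic integer. Fix also a finite set $S$ of places, containing the infinite ones, such that $a$, $p$ and $\theta$ are $S$-units. By (\ref{EI}), the number $a^{i}\theta^{j}$ is a root of unity only if $i=j=0$. The logarithmic embedding of the $S$-units has discrete image, and its kernel consists of the roots of unity. So there is $c_{1}>0$ with
\begin{equation}
h(a^{i}\theta^{j})\ge c_{1}(|i|+|j|)\quad\mbox{for all }i,j\in\mathbb{Z}.\label{EH}
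\end{equation}

For a tuple $\mathbf{x}=(x_{1},\ldots,x_{s})$ of nonzero algebraic integers in $F$, set
\[
\mathcal{N}(\mathbf{x})=\prod_{l=1}^{s}\prod_{v\in S}|x_{l}|_{v},\qquad H(\mathbf{x})=\prod_{v}\max_{l}|x_{l}|_{v},
\]
and let $\mathcal{M}(\mathbf{x})$ be the largest modulus of a conjugate of some $x_{l}$. Each inner product in $\mathcal{N}(\mathbf{x})$ is at least $1$, so $\mathcal{N}$ does not increase on passing to a subtuple. We need the following consequences of the subspace theorem, due to Evertse \cite[Theorems 1 and 2]{Ev}.

\begin{thm}
\label{TE}For $s\ge1$ and $\delta>0$ there exists $C=C(F,S,s,\delta)$ such that every $\mathbf{x}$ as above satisfies the following.
\begin{enumerate}
\item If $x_{1}+\cdots+x_{s}=0$ and no proper nonempty subsum vanishes, then $H(\mathbf{x})\le C\mathcal{N}(\mathbf{x})^{2}$.
\item If no nonempty subsum vanishes, then for each $v\in S$,
\[
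\max_{l}|x_{l}|_{v}\le C\,\mathcal{N}(\mathbf{x})\,\mathcal{M}(\mathbf{x})^{\delta}\,|x_{1}+\cdots+x_{s}|_{v}.
\]
\end{enumerate}
\end{thm}

Part (1) restates the fact that only finitely many such projective solutions have $\mathcal{N}(\mathbf{x})\le H(\mathbf{x})^{1/2}$.

If $\xi$ has level $n$, we define the \emph{depth} of the position $j$ in its $\beta$-expansion to be $n-j\log|\beta|$. The next lemma is the repulsion property mentioned in the introduction. It is important that $R$ grows only polynomially with $k$.

\begin{lem}
\label{LR}There exists $C_{1}\ge1$ with the following property. Let $k\ge1$ and $R=C_{1}k^{3}$. Suppose that $\xi,\xi'$ have levels $n,n'$, that $\Delta:=n-n'\le n'$, and that $\Delta$ is sufficiently large in terms of $k$. Then one of the four expansions of $\xi$ and $\xi'$ has more than $k$ nonzero digits with depth in $(\Delta/R,\Delta]$.
\end{lem}

\begin{proof}
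Assume the conclusion fails. The constant $C_{1}$ will be chosen below. Implied constants without a subscript are independent of $k$ and $R$, and we take $\Delta\ge R$.

We first shorten each of the four expansions. Discard the digits of depth greater than $\Delta$. Collect those of depth at most $\Delta/R$ into a single term $c\beta^{J}$, where $J$ is the least position of depth at most $\Delta/R$. The coefficient $c$ is a polynomial in $\beta$ of degree $O(\Delta/R)$ with bounded integer coefficients, so $h(c)=O(\Delta/R)$. Denote the resulting sums by $u,w$ for $\xi$ and by $u',w'$ for $\xi'$, where $u,u'$ are in base $a$ and $w,w'$ are in base $\theta$. Each has at most $k+1$ nonzero terms, which we order by increasing depth.

By Lemma \ref{LE} and $n'\ge\Delta$, these sums approximate $\kappa_{a}\xi$, $\kappa_{\theta}\xi$, $\kappa_{a}\xi'$ and $\kappa_{\theta}\xi'$ with relative error $O(e^{-\Delta})$. Consequently
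\begin{equation}
|uw'-u'w|=O(e^{n+n'-\Delta}).\label{ES}
\end{equation}
Any nonempty initial segment of one of the four sums approximates the same number with relative error $O(e^{-\Delta/R})$. In particular it is nonzero.

Expand $uw'-u'w$ without collecting like terms. This produces at most $2(k+1)^{2}$ terms $c\,a^{i}\theta^{j}$, with $0\ne c\in\mathbb{Z}[\theta]$ and $h(c)=O(\Delta/R)$. We call $(i\log a,j\log|\theta|)$ the \emph{location} of such a term. The exponents $i$ and $j$ vary in intervals of length $O(\Delta)$. Divide all terms by the least powers of $a$ and $\theta$ that occur, and multiply them by a suitable power $p^{O(\Delta)}$. We obtain a tuple $\mathbf{x}$ of algebraic integers, and since the common factor is an $S$-unit,
\begin{equation}
\log\mathcal{M}(\mathbf{x})\le C_{2}\Delta\quad\mbox{and}\quad\log\mathcal{N}(\mathbf{x})\le C_{2}k^{2}\Delta/R.\label{EN}
\end{equation}
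Here $C_{2}\ge1$ is independent of $k$ and $R$.

Partition the terms into minimal vanishing subsums and a remainder, possibly empty, which has no nonempty vanishing subsum. Suppose that $c\,a^{i}\theta^{j}$ and $c'a^{i'}\theta^{j'}$ lie in the same minimal vanishing subsum. By Theorem \ref{TE}(1) and (\ref{EN}), their ratio has height at most $2C_{2}k^{2}\Delta/R+O_{k}(1)$. For large $\Delta$ this gives $h(a^{i-i'}\theta^{j-j'})=O(k^{2}\Delta/R)$. By (\ref{EH}), the two locations therefore differ in each coordinate by at most
\[
\rho:=C_{3}k^{2}\Delta/R,
\]
where $C_{3}\ge C_{2}$ is independent of $k$ and $R$. We now set $C_{1}=16C_{3}$, so that
\[
\log\mathcal{N}(\mathbf{x})\le\Delta/16\quad\mbox{and}\quad\Delta/R+k\rho\le\Delta/8.
\]

The terms of the remainder add up to $uw'-u'w$. Apply Theorem \ref{TE}(2) to them, with $\delta=1/(16C_{2})$ and the place given by $F\subset\mathbb{C}$. The common factor cancels from the two sides. By (\ref{ES}), every term of the remainder has modulus
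\begin{equation}
O_{k}(e^{n+n'-7\Delta/8}).\label{ER}
\end{equation}

Let $u_{0}$ be the longest initial segment of $u$ in which consecutive depths differ by at most $\rho$, and define $w_{0}'$ from $w'$ in the same way. All terms of $u_{0}$ and $w_{0}'$ have depth at most $\Delta/R+k\rho\le\Delta/8$. Their first terms have moduli comparable to $e^{n}$ and $e^{n'}$, and their other terms have nonzero integer coefficients. So each term of the product $u_{0}w_{0}'$ has modulus at least a constant times $e^{n+n'-\Delta/4}$. By (\ref{ER}) it is not in the remainder, and hence it belongs to a minimal vanishing subsum.

That subsum contains only terms of $u_{0}w_{0}'$. Indeed, the location of any other term of $uw'$ differs by more than $\rho$, in some coordinate, from the locations of all terms of $u_{0}w_{0}'$. The terms of $u'w$ are also too far away, since their first coordinates are at most $n'=n-\Delta$, whereas those in $u_{0}w_{0}'$ are at least $n-\Delta/8$.

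Thus the terms of $u_{0}w_{0}'$ form a union of vanishing subsums, and $u_{0}w_{0}'=0$. This is impossible, since both factors are nonempty initial segments.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PC}]
Let $0<\eta<\frac{1}{2}$ be small, let $k$ be large, and let $R=C_{1}k^{3}$. Let $\Delta_{0}$ be the threshold for $\Delta$ in Lemma \ref{LR}. Fix $1\le M\le N$, and let $\mathcal{R}$ be the set of levels in $[M,2M)$ that are counted in the proposition. For $n\in\mathcal{R}$ choose a corresponding frequency $\xi_{n}$.

Let $B(n)$ be the set of integers $0\le i\le\log_{2}N$ such that either $2^{i}<\Delta_{0}$, or one of the two expansions of $\xi_{n}$ has more than $k$ nonzero digits with depth in $(2^{i}/R,2^{i+1}]$. By Lemma \ref{LE} there are $O_{L}(\log N)$ nonzero digits in all, and each lies in $O(\log2R)$ of these windows. Hence
\[
\#B(n)=O_{L}\Bigl(\frac{\log2k}{k}\log N\Bigr)+O_{k}(1).
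\]
We fix $k$ so that $\#B(n)\le\eta\log_{2}N$ for all large $N$. By Lemma \ref{LR}, for $n,n'\in\mathcal{R}$,
\begin{equation}
2^{i}\le n-n'<2^{i+1}\quad\Longrightarrow\quad i\in B(n)\cup B(n').\label{EB}
\end{equation}

Fix a set $B$, and let $g(i)$ be the largest number of $n\in\mathcal{R}$ with $B(n)=B$ in a half-open interval of length $2^{i}$. Then $g(0)\le1$ and $g(i+1)\le2g(i)$. If $i\notin B$, then (\ref{EB}) shows that those $n$ in an interval of length $2^{i+1}$ form a set of diameter less than $2^{i}$, so $g(i+1)=g(i)$. It follows that each value $B$ is taken at most $2^{\#B}\le N^{\eta}$ times.

The number of possible sets $B$ is $O(N^{\phi(\eta)})$, where $\phi$ is the binary entropy function. Summing over dyadic $M$, the total number of levels is $O(N^{\eta+\phi(\eta)}\log N)$. It remains to choose $\eta$ with $\eta+\phi(\eta)<\epsilon$.
\end{proof}

\section{\label{S4}Proof of Proposition \ref{PT}}

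We first construct the exceptional set.

\begin{lem}
\label{LX}There exists $E\subset\mathbb{N}$, with $\#(E\cap[1,N])=O_{\epsilon}(N^{\epsilon})$ for every $\epsilon>0$, with the following property. For each $L\in\mathbb{N}$ and all sufficiently large $n\notin E$, we have $|\widehat{\mu}(\xi)|\le n^{-L}$ whenever
\begin{equation}
n^{-L}\le|\xi|a^{-n}\le n^{L}\quad\mbox{and}\quad W_{a}(\xi)\le L\log n.\label{EX}
\end{equation}
\end{lem}

\begin{proof}
Let $E_{L}$ be the set of $n$ for which some $\xi$ satisfies (\ref{EX}) and $|\widehat{\mu}(\xi)|>n^{-L}$. If $n\le N$, then (\ref{EP}) shows that such a $\xi$ has
\[
W_{a}(\xi)+W_{\theta}(\xi)\le(1+c_{0}^{-1})L\log N.
\]
Moreover $\log|\xi|$ is within $L\log N$ of $n\log a$. Thus the levels which arise are $O_{L}(N)$, each arises from $O_{L}(\log N)$ values of $n$, and $|\xi|<1$ is possible for only $O_{L}(\log N)$ values of $n$. Proposition \ref{PC} gives $\#(E_{L}\cap[1,N])=O_{L,\epsilon}(N^{\epsilon})$ for every $\epsilon>0$.

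Choose $N_{1}<N_{2}<\cdots$ such that $\#(E_{L}\cap[1,N])\le N^{1/L}$ for $N\ge N_{L}$. Since the sets $E_{L}$ increase with $L$, the set $E=\bigcup_{L}(E_{L}\cap[N_{L},\infty))$ is as required.
\end{proof}

The frequencies that we shall meet are covered by the next lemma.

\begin{lem}
\label{LS}Let $\xi=\sum_{i=1}^{r}h_{i}a^{n_{i}}\ne0$, where $n_{i}\ge0$ and $h_{i}$ are integers and $|h_{i}|\le H$. Then $W_{a}(\xi)=O_{r}(\log2H)$, and $\frac{1}{2}\le|\xi|a^{-n_{i}}\le rH$ for some $i$.
\end{lem}

\begin{proof}
We have $W_{a}(h_{i}a^{n_{i}})=W_{a}(h_{i})=O(\log2H)$, and $W_{a}^{1/2}$ is subadditive. This proves the first claim.

For the second, assume $n_{1}\ge\cdots\ge n_{r}$. Since $|\xi|\ge a^{n_{r}}$, there is a least $i$ with $a^{n_{i}}\le2|\xi|$. The sum $\sum_{l<i}h_{l}a^{n_{l}}$ is either zero, or a nonzero multiple of $a^{n_{i-1}}>2|\xi|$. In both cases $|\xi|\le|\sum_{l\ge i}h_{l}a^{n_{l}}|\le rHa^{n_{i}}$.
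\end{proof}

\begin{proof}[Proof of Proposition \ref{PT}]
Let $E$ be the set from Lemma \ref{LX}. We may assume that $n$ and $N$ are large. For an arc $I$, let $F_{I}$ be the Fej\'er mean of $1_{I}$ of degree $H$. It takes values in $[0,1]$, has mean $|I|$, and differs from $1_{I}$ by $O(H^{-1/2})$ outside the $H^{-1/2}$-neighbourhood of the endpoints of $I$. By Lemma \ref{LF}, uniformly in $j\ge0$,
\begin{equation}
\int|F_{I}-1_{I}|(a^{j}x)\,d\sigma(x)=O(H^{-\gamma/2})\quad\mbox{for }\sigma\in\{\mu,\m\}.\label{EF}
\end{equation}

For part (1) take $H=\lceil n^{6/\gamma}\rceil$, and consider
\[
Q(x)=(F_{I}(a^{n}x)-|I|)\,F_{I'}(a^{n'}x).
\]
This is a sum of $O(H^{2})$ exponentials with coefficients of modulus at most $1$. Their frequencies are $\xi=ha^{n}+h'a^{n'}$, with $0<|h|\le H$ and $|h'|\le H$. The terms with $\xi=0$ add up to $\int Q\,d\m$.

Suppose $\xi\ne0$. Then $|\xi|\ge a^{n}/2$ if $a^{n-n'}\ge2H$, and $|\xi|\ge a^{n'}>a^{n}/(2H)$ otherwise. Also $|\xi|\le2Ha^{n}$. Together with Lemma \ref{LS}, this shows that (\ref{EX}) holds for every large enough constant $L$. Hence
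\[
\int Q\,d\mu=\int Q\,d\m+O(H^{2}n^{-L})=\int Q\,d\m+O(n^{-3}),
\]
and (\ref{EF}) gives
\[
\mu(A\cap A')-|I|\,\mu(A')=\mathrm{Cov}_{\m}(A,A')+O(n^{-3}).
\]
The case $I'=\mathbb{R}/\mathbb{Z}$ is the first assertion of (1), and the second then follows.

For part (2) take $H=\lceil N^{2(r+1)/\gamma}\rceil$ and $Q(x)=\prod_{i}F_{I_{i}}(a^{n_{i}}x)$. Let $L$ be large in terms of $r$. By Lemma \ref{LS} and $n_{i}\ge\sqrt{N}$, each nonzero frequency of $Q$ satisfies (\ref{EX}) with $n=n_{i}$ for some $i$. Therefore
\[
\Bigl|\int Q\,d\mu-\int Q\,d\m\Bigr|\le(2H+1)^{r}N^{-L/2}\le N^{-r-1}.
\]
Replacing the factors of $Q$ by indicator functions one at a time, using (\ref{EF}), completes the proof.
\end{proof}

\section{\label{S5}Proofs of Theorems \ref{T1} and \ref{T2}}

Let $E$ be the set from Proposition \ref{PT}. We use the following quantitative Borel--Cantelli lemma (see \cite[Lemma 1.5]{H}).

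\begin{lem}
\label{LH}Let $f_{n}$ be random variables with values in $[0,1]$, and let $\varphi_{n}\ge\mathbb{E}f_{n}$ be numbers with $\Phi(N)=\sum_{n\le N}\varphi_{n}\rightarrow\infty$. Suppose that the variance of $\sum_{M<n\le N}f_{n}$ is $O(\Phi(N)-\Phi(M))$, uniformly in $M<N$. Then almost surely, for every $\epsilon>0$,
\[
\sum_{n\le N}(f_{n}-\mathbb{E}f_{n})=O(\Phi(N)^{1/2+\epsilon}).
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{T1}]
Write $A_{n}=A(n,I_{n})$. By Lemma \ref{LF} we may assume that $\psi(1)>0$.

We first deal with the times in $E$. Let $\delta=\min\{\gamma,\frac{1}{2}\}$. Monotonicity gives $\psi(n)\le\Psi(n)/n$, so by Lemma \ref{LF},
\[
\mu(A_{n})+\psi(n)=O(\psi(n)^{\delta})=O(\Psi(n)^{\delta}n^{-\delta}).
\]
The sparseness of $E$ implies $\sum_{n\in E}n^{-\delta}<\infty$. Hence the series
\[
\sum_{n\in E}\Psi(n)^{-\delta}(1_{A_{n}}(x)+\psi(n))
\]
has finite integral, and for $\mu$-a.e.\ $x$,
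\begin{equation}
\sum_{n\in E,\:n\le N}(1_{A_{n}}(x)+\psi(n))=O_{x}(\Psi(N)^{\delta}).\label{EE}
\end{equation}

Set $f_{n}=1_{A_{n}}$ for $n\notin E$, and $f_{n}=0$ for $n\in E$. By Proposition \ref{PT}(1),
\begin{equation}
\sum_{n\le N}\int f_{n}\,d\mu=\sum_{n\notin E,\:n\le N}\psi(n)+O(1).\label{EM}
\end{equation}
If $\Psi$ is bounded, the theorem follows from (\ref{EE}), (\ref{EM}) and the Borel--Cantelli lemma.

Suppose $\Psi$ is unbounded. For $n'<n$, the invariance of $\m$ under multiplication by $a$ modulo $1$ gives
\[
\m(A_{n}\cap A_{n'})=\m\{y\in I_{n'}\::\:a^{n-n'}y\in I_{n}\}=\psi(n)\psi(n')+O(\psi(n)a^{n'-n}).
\]
So for $n\notin E$, Proposition \ref{PT}(1) yields
\[
\sum_{n'\le n}|\mathrm{Cov}_{\mu}(A_{n},A_{n'})|=O(\psi(n)+n^{-2}).
\]
Lemma \ref{LH} therefore applies, with $\varphi_{n}$ a constant multiple of $\psi(n)+n^{-2}$. Combining its conclusion with (\ref{EE}) and (\ref{EM}) proves the asymptotic formula.
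\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $G_{N}$ be the set of integers in $[\sqrt{N},N]\setminus E$. It omits $O(\sqrt{N})$ of the integers in $[0,N]$.

We start with (\ref{ED}). Let $I$ be an arc and $f=1_{I}-|I|$. The operator $\mathcal{L}f(x)=a^{-1}\sum_{j=0}^{a-1}f((x+j)/a)$ satisfies $\|\mathcal{L}^{n}f\|_{\infty}\le a^{-n}$. Put $u=\sum_{n\ge1}\mathcal{L}^{n}f$ and $g(x)=f(x)+u(x)-u(ax)$. Then $|u|\le1$ and $\mathcal{L}g=0$, so under $\m$ the functions $g(a^{n}x)$ are bounded reverse martingale differences. By Azuma's inequality,
\[
\int\Bigl(\sum_{n\in G_{N}}f(a^{n}x)\Bigr)^{2r}d\m(x)=O_{r}(N^{r})\quad\mbox{for every }r\ge1,
\]
the omitted indices changing the sum by only $O(\sqrt{N})$. Expanding the power and applying Proposition \ref{PT}(2), we get the same bound for $\mu$.

Now consider the $O(N^{2})$ arcs with endpoints in $N^{-1}\mathbb{Z}$. The sum exceeds $N^{1/2+\epsilon}$ in modulus for one of them only on a set of $\mu$-measure $O_{r}(N^{2-2r\epsilon})$, which is summable when $r$ is large. Approximating an arbitrary arc from inside and outside by these arcs gives (\ref{ED}).

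We turn to Poisson genericity. Fix $T\in\mathbb{N}$, and let $N=Ta^{k}$. A word $\omega$ of length $k$ corresponds to an $a$-adic arc $I_{\omega}$, and it occurs at position $n$ when $x\in A(n,I_{\omega})$. Only $O(\sqrt{N})=o(a^{k})$ words occur at a position in $[0,N]\setminus G_{N}$, so from now on we count only occurrences in $G_{N}$.

Let $J_{1},\ldots,J_{r}\subset[0,T]$ be intervals with rational endpoints. Let $\mathcal{T}$ be the set of tuples in $G_{N}^{r}$ with $n_{i}\in a^{k}J_{i}$ and with $|n_{i}-n_{j}|\ge k$ for $i\ne j$. For $t\in\mathcal{T}$, let $D_{t}$ be the event that the same word occurs at all entries of $t$, and set
\[
M_{k}=a^{-k}\sum_{t\in\mathcal{T}}1_{D_{t}}.
\]
Since $\m(D_{t})=a^{-(r-1)k}$, we have $\int M_{k}\,d\m\rightarrow\prod_{i}|J_{i}|$.

Suppose that exactly $s$ entries of $t'$ are at distance less than $k$ from an entry of $t$. If $s=0$, then $D_{t}$ and $D_{t'}$ are independent under $\m$. For each $s\ge1$ there are $O(k^{s}a^{(2r-s)k})$ such pairs. Revealing last the words at the other $r-s$ entries of $t'$, we see that $\m(D_{t}\cap D_{t'})\le a^{-(r-1)k-(r-s)k}$. Thus $M_{k}$ has variance $O(k^{r}a^{-k})$ under $\m$.

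Write each $D_{t}$ as a disjoint union over the words $\omega$. By Proposition \ref{PT}(2), the first two moments of $M_{k}$ under $\mu$ differ from those under $\m$ by $O(N^{-1})$. The variances under $\mu$ are therefore summable, and
\begin{equation}
M_{k}(x)\rightarrow\prod_{i=1}^{r}|J_{i}|\quad\mbox{for }\mu\mbox{-a.e. }x.\label{EK}
\end{equation}

Call a word \emph{crowded} if it has two occurrences at distance less than $k$. There are $O(ka^{k})$ pairs of distinct positions this close. For each pair, the two words agree with $\m$-probability $a^{-k}$, and hence with $\mu$-probability $O(a^{-k})$ by Proposition \ref{PT}(2). So the proportion of crowded words has mean $O(ka^{-k})$, and for $\mu$-a.e.\ $x$ it is $O_{x}(a^{-k/2})$.

Fix $x$ for which this bound and (\ref{EK}) hold for all choices of $T$, $r$ and $J_{i}$. Let $Y(\omega)$ be the number of occurrences of $\omega$. At least $Y(\omega)/k$ of them are pairwise at distance $k$ or more. Hence (\ref{EK}), applied to $2r$ copies of $[0,T]$, shows that the average of $Y^{2r}$ over all words is $O(k^{2r})$. By the Cauchy--Schwarz inequality, crowded words contribute $O(k^{r}a^{-k/4})$ to the average of $Y^{r}$.

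It follows that the $r$th factorial moment measure of our point process gives mass $M_{k}(x)+o(1)$ to $J_{1}\times\cdots\times J_{r}$. By (\ref{EK}) and the method of moments, the counts in disjoint rational intervals converge jointly to independent Poisson variables, whose means are the lengths of the intervals. Thus $x$ is Poisson generic.
\end{proof}

\end{document}
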